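\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{definition}[theor]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\PP{\mathbb P}
\def\M{\mathcal M}\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}\def\grad{\operatorname{grad}}

\title{Proof of the freeness property for the Hecke algebras of all Shephard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We extend the Brou\'e-Malle-Rouquier freeness theorem to all Artin groups and all complex braid groups, with polynomial relations of any degrees not smaller than the orders of the reflections. The generic Hecke algebra has a basis indexed by the corresponding quotient group, which is in general infinite. We also prove that the coset complex of every Shephard group is CAT(0). Both results rest on a monotonicity property of Dunkl metrics.
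\end{abstract}
\maketitle

\section{Introduction}

In 1998, Brou\'e, Malle and Rouquier \cite{BMR} defined the Hecke algebra of a finite complex reflection group $W$ by imposing a polynomial equation on each braided reflection, and predicted that it has a basis indexed by $W$. This was confirmed case by case. The last groups were $G_{20}$ and $G_{21}$, treated by Marin \cite{Ma}, and $G_{17}$, $G_{18}$, $G_{19}$, treated by Tsuchioka \cite{Ts}. The companion conjecture on symmetrising traces has recently been settled as well \cite{CCPP}.

The groups $G_{20}$ and $G_{21}$ are obtained from dihedral Artin groups by giving the generators order $2$ or $3$. The same construction applies to any Coxeter diagram and any orders. It yields a \emph{Shephard group}, usually infinite, together with a Hecke algebra deforming its group algebra. It is natural to ask whether freeness is a feature of the finite groups or a general fact. When all the orders are $2$, it is the basis theorem for Iwahori-Hecke algebras \cite{Bou}. Etingof and Rains \cite{ER} proved it for the closely related deformations of polygon groups. Etingof \cite{Et} showed that the Hecke algebra of a good complex orbifold is flat over \emph{formal} parameters if $\pi_2\otimes\mathbb Q=0$. His criterion requires topological information of the kind predicted by the $K(\pi,1)$ conjecture, and it gives no spanning set over the polynomial parameters.

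In this paper we prove freeness for all diagrams and all orders, and also for the higher degree Hecke algebras of all complex braid groups. The proof uses neither the classification nor the known finite cases. Rewriting rules are supplied by geodesics, and for this we need a curvature theorem: the coset complex of every Shephard group is CAT(0). This is Moussong's theorem when the orders are $2$ (see \cite{Dav}). Goldman obtained it for a class of groups with finite local groups \cite{Go1} and in dimension two \cite{Go2}. It is the finite order counterpart of conjectures made by Charney and Davis \cite{CD}, Allcock \cite{All}, and Panov and Petrunin \cite{PP}.

The main new tool concerns the flat metrics of Couwenberg, Heckman and Looijenga \cite{CHL}. We show that, after a suitable change of coordinates, these metrics decrease when their cone angles decrease. This transports curvature bounds along the family, and it also provides the order in which braids are rewritten.

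Section 2 states the results and reduces freeness to a spanning statement. Section 3 describes the rewriting method, and section 4 constructs the metrics. Complex braid groups are treated in section 5, and Artin groups in section 6.

\section{Definitions and preliminaries}

Throughout, $B$ is one of the following groups.
\begin{itemize}
\item The braid group $\pi_1(X/W)$ of a finite unitary reflection group $W\subset U(V)$, where $X$ is the complement of the reflecting hyperplanes. Then $s$ runs over the distinguished reflections of $W$, and $\sigma$ over the associated braided reflections \cite{BMR}.
\item The Artin group of an arbitrary Coxeter system $(W,S)$ with $S$ finite. Then $s$ runs over $S$, and $\sigma$ over the conjugates of the corresponding generator.
\end{itemize}
Let $o(s)$ be the order of $s$. We fix integers $k_s\ge o(s)$ and indeterminates $a_{s,i}$, $0\le i<k_s$, which depend only on the conjugacy class of $s$. We put $R=\Z[a_{s,i},a_{s,0}^{-1}]$.

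\begin{definition}
Let $N$ be the normal subgroup of $B$ generated by the $\sigma^{k_s}$, and $G=B/N$. The generic Hecke algebra $H$ is the quotient of $RB$ by the relations $\sigma^{k_s}=\sum_{i<k_s}a_{s,i}\sigma^i$.
\end{definition}

The \emph{parabolic subgroups} of a complex braid group are the conjugates of the braid groups of the stabilizers $W_p$, $p\in V$. These embed in $B$ by \cite[\S2D]{BMR}. For an Artin group we reserve the name for the conjugates of the Artin groups $B_T$, where $T\subset S$ generates a finite subgroup of $W$. These embed in $B$ by \cite{vdL}. So a parabolic subgroup $P$ is always a complex braid group, and it has its own quotient $G(P)$ and algebra $H(P)$.

\begin{theor}\label{main}
The algebra $H$ is a free $R$-module, and some set of representatives of $G$ in $B$ is a basis. For every parabolic subgroup $P$, the map $G(P)\to G$ is injective, and $H$ is a free left $H(P)$-module with a basis indexed by $G(P)\backslash G$.
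\end{theor}

When $B$ is an Artin group, the \emph{coset complex} is the geometric realization of the poset of cosets of the images of the $B_T$ in $G$. Its Moussong metric is recalled in section 6.

\begin{theor}\label{cat}
For every Artin group and all $k_s\geq2$, the coset complex of $G$ is CAT(0). For both kinds of groups $B$, every finite subgroup of $G$ lies in a finite subgroup of the form $G(P)$.
\end{theor}

We refer to \cite{BH} for metric geometry. Images modulo $N$ are denoted by a bar.

\begin{definition}
A Euclidean (resp.\ spherical) \emph{model} is a complete simply connected length space $\hat Y$, on which $B$ acts isometrically with compact quotient, such that:
\begin{enumerate}
\item Each point $p$ is the centre of an open ball $U_p$ which is disjoint from $bU_p$ for $b$ outside the stabilizer $B_p$. This ball is $B_p$-isometric to a ball about the apex of a Euclidean (resp.\ spherical) cone.
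\item Each $B_p$ is parabolic, its own parabolic subgroups are the stabilizers of the points of $U_p$, and $G(B_p)\to G$ is injective.
\item The space $Y=N\backslash\hat Y$ is CAT(0) (resp.\ CAT(1)), and its second cohomology with any constant coefficients vanishes.
\end{enumerate}
\end{definition}

The following variant of Etingof's criterion leaves only a spanning problem.

\begin{prop}\label{indep}
Assume that $B$ has a model for which all the $H(B_p)$ are free over $R$. Then elements of $B$ with distinct images in $G$ are linearly independent in $H$.
\end{prop}
\begin{proof}
Let $\mathfrak m\subset\C\otimes R$ be the maximal ideal at which $H$ specializes to $\C G$. Since $\bigcap\mathfrak m^j=0$, it suffices to find, for each Artinian local quotient $A$ of $\C\otimes R$ at $\mathfrak m$, an $A$-free $A\otimes H$-module which reduces to $\C G$. By induction, suppose that $A\to A'$ has a kernel of length one and that such a module $M'$ is given over $A'$.

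As $\hat Y$ is simply connected, $B$-modules are the same as equivariant local systems on $\hat Y$. We may therefore lift $M'$ locally on $O=B\backslash\hat Y$. Over the image of $U_p$, a lift is an $A$-free $A\otimes H(B_p)$-module reducing to $M'$. Now $\C G$ is free over $\C G(B_p)$. By Nakayama's lemma, $M'$ is free over $A'\otimes H(B_p)$, and any lift is free over $A\otimes H(B_p)$. Hence local lifts exist and are isomorphic, with automorphism group $\mathrm{End}_{B_p}(\C G)$.

An endomorphism $f$ corresponds to the locally constant function with value $gf(g^{-1})$ on $g\bar U_p$. So the obstruction to gluing lies in $\mathrm H^2(O,\varpi_*\C G)$, where $\varpi:Y\to O$ is the projection. Preimages of small balls are disjoint unions of cones, so this group is $\mathrm H^2(Y,\C G)=0$.
\end{proof}

\section{General method}

The spanning set is obtained in three steps.
\begin{enumerate}
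\item A braid is represented by a polygon in a model.
\item It is rewritten at each corner, using the Hecke algebra of the stabilizer.
\item The polygons that remain are geodesics of $Y$, so they are determined by their ends.
\end{enumerate}
Polygons may run inside the singular set, where stabilizers are infinite. For this reason the local rules are stated for double cosets.

\subsection{Local rules}

Let $P,Q$ be parabolic subgroups. A subset $\M\subset B$ is \emph{$(P,Q)$-reduced} if it satisfies two conditions. First, its elements lie over distinct double cosets of $\bar P\backslash G/\bar Q$. Second, for each $\nu\in\M$ there is a parabolic subgroup $Q_\nu$ of $Q$ such that
\[ Q_\nu\subset\nu^{-1}P\nu,\qquad \bar Q_\nu=\bar\nu^{-1}\bar P\bar\nu\cap\bar Q. \]
Two points $u,v$ of a Euclidean cone are \emph{opposite} if $|u|=|v|=d(u,v)/2$.

\begin{definition}
Let a complex braid group $B$ act isometrically on a Euclidean cone, fixing the apex, with parabolic stabilizers. The cone is \emph{good} if the following holds for all points $u,v$.
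\begin{itemize}
\item[(C1)] The distance $d(\bar u,g\bar v)$, $g\in G$, takes finitely many values.
\item[(C2)] For each parabolic subgroup $P$ of $B_u$ there is a $(P,B_v)$-reduced set $\M$ with $\bar u$ opposite to $\bar\nu\bar v$ for all $\nu\in\M$, such that $H$ is spanned by $P\M B_v$ and by the $b\in B$ for which $u$ and $bv$ are not opposite.
\item[(C3)] For each parabolic subgroup $P$ of $B$ there is a $(P,B_v)$-reduced set $\M$ such that $P\M B_v$ spans $H$.
\end{itemize}
\end{definition}

Any cone is good for the trivial group, and an invariant subcone of a good cone is good. A product of good cones is good for the product group. Indeed, parabolic subgroups of a product are products, and two points are opposite exactly when all their components are.

\subsection{Rewriting along polygons}

Let $\hat Y$ be a model whose tangent cones are good. Fix $x,y\in\hat Y$ and a parabolic subgroup $P$ of $B_x$. Let $F_{\le L}=F_{\le L}(x,y)$ be the span in $H$ of the $b\in B$ with $d(x,by)\le L$, and define $F_{<L}$ likewise.

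\begin{prop}\label{rewrite}
Let $L\ge0$, with $L\le\pi$ if the model is spherical.
\begin{enumerate}
\item For some $\eps>0$, no distance $d(x,by)$ lies in $(L,L+\eps)$, and no distance $d(\bar x,g\bar y)$ lies in $(L-\eps,L)$.
\item There is a set $\M_L\subset B$, with $d(\bar x,\bar\nu\bar y)=L$ for all $\nu\in\M_L$, such that $P\M_LB_y$ spans $F_{\le L}$ modulo $F_{<L}$.
\item This set is $(P,B_y)$-reduced, unless the model is spherical and $L=\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\gamma:[0,1]\to O=B\backslash\hat Y$ be an $L$-Lipschitz path joining the images of $x$ and $y$. Cut it into finitely many pieces, each contained in the image of a ball $U_p$ centred above one of its two ends. Replace each piece by the radial segment with the same ends, discard constant segments, and lift. We get a polygon with vertices $x=p_0,\dots,p_m=b_\gamma y$ and edges $e_1,\dots,e_m$. Its length is at most $L$, and in case of equality it projects onto $\gamma$. The stabilizer $B_{e_j}$ of an interior point of $e_j$ is also the stabilizer of the direction of $e_j$ at either end.

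Given $b_j\in B_{p_j}$, the edges $b_0\cdots b_{j-1}e_j$ form a \emph{bent} polygon of the same length, from $x$ to $b_0\cdots b_mb_\gamma y$. Put $B_\gamma=B_{p_0}\cdots B_{p_m}b_\gamma$.

Consider a path from $x$ to $by$ whose projection is uniformly close to $\gamma$. At the cutting times it passes near translates $p'_j$ of the $p_j$. Distinct translates of a ball $U_p$ are disjoint, so each pair $(p'_{j-1},p'_j)$ is a translate of $(p_{j-1},p_j)$. Hence $b\in B_\gamma$. By the Arzel\`a-Ascoli theorem, there are $\eps>0$ and finitely many distinct paths $\gamma$ such that the $B_\gamma$ contain every $b$ with $d(x,by)<L+\eps$. This proves the first half of (1).

By (C1), the images in $Y$ of the bent polygons have finitely many possible angles. So each of them either is a local geodesic of length $L$, hence a geodesic, or has its ends at distance at most $L-\eps'$, for a fixed $\eps'>0$. This proves the second half.

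If the polygon of $\gamma$ is shorter than $L$, then $B_\gamma\subset F_{<L}$. Otherwise we rewrite $B_\gamma$ from left to right, starting with $P_0=P$. At $p_0$ we apply (C3) to $P_0$ and the direction of $e_1$. At $p_j$, for $0<j<m$, we apply (C2) to $P_j$ and the directions of $e_j$ and $e_{j+1}$. For each element $\nu_j$ of the resulting set we continue with $P_{j+1}=Q_{\nu_j}\subset B_{e_{j+1}}$.

The terms discarded by (C2) have a corner of angle less than $\pi$, so they lie in $F_{<L}$. In the other terms, the factor $B_{e_{j+1}}$ is absorbed by $B_{p_{j+1}}$. The factor $P_j$ moves to the left, because $\nu_0\cdots\nu_{j-1}P_j\subset P\nu_0\cdots\nu_{j-1}$. Let $\M_L$ consist of all the products $\nu=\nu_0\cdots\nu_{m-1}b_\gamma$ so obtained. The bent polygon of $\nu$ projects to a local geodesic of $Y$, and (2) follows.

For (3), let $g\in\bar P$ satisfy $g\bar\nu\bar y=\bar\nu'\bar y$. Geodesics of length $L$ are determined by their ends, so $g$ maps the geodesic of $\nu$ to that of $\nu'$. In particular both come from the same $\gamma$. Comparing the first edges gives $\nu_0=\nu'_0$ and $\bar\nu_0^{-1}g\bar\nu_0\in\bar P_1$. Repeating this edge by edge gives $\nu=\nu'$ and $\bar\nu^{-1}g\bar\nu\in\bar Q_\nu$, where $Q_\nu=b_\gamma^{-1}P_mb_\gamma$.
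\end{proof}

By (1), the distances $d(x,by)$ in the allowed range form a well-ordered set, so we may argue by induction on them. Also, the distances $d(\bar x,g\bar y)$ take finitely many values in $[0,\pi]$.

\subsection{From rules to a basis}\label{basis}

Suppose that Proposition \ref{indep} applies, and that each parabolic subgroup $P$ admits a $(P,1)$-reduced set $\M$ such that $P\M$ spans $H$. For $P=1$, the set $\M$ is then a basis of $H$. It maps onto $G$, as one sees by specializing to $\Z G$. For $P=B_p$, multiply $\M$ by a basis of $H(P)$ representing $G(P)$. The products span $H$ and have distinct images in $G$, so they form a basis. Thus Theorem \ref{main} for $B$ follows from the same theorem for the $B_p$.

\section{A decreasing family of metrics}

In this section $W\subset U(V)$ is finite and irreducible of rank $n$. Let $\alpha_s$ be a linear form defining the hyperplane of $s$, and $\Pi_s$ the orthogonal projection onto its normal line. Put
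\[ \kappa_s=1-\frac{o(s)}{k_s},\qquad \Omega=\sum_s\kappa_s\Pi_s\frac{d\alpha_s}{\alpha_s},\qquad \sum_s\kappa_s\Pi_s=c\cdot\mathrm{Id},\qquad \beta=1-ct. \]
Let $I=\{t\in[0,1]:\beta>0\}$, with closure $\bar I$. The Dunkl connection $\nabla=d-t\Omega$ on the tangent bundle of $X$ is flat and torsion-free \cite{BMR,CHL}. The Euler field $E$ satisfies $\nabla E=\beta\,\mathrm{Id}$.

For $p\ne0$, write $W_p=\prod_{i\geq1}W_i$ with $W_i$ irreducible, and accordingly $V=V_0\oplus\bigoplus V_i$. Objects attached to $W_i$ carry an index $i$. Clearly $c_i\le c$.

We call the situation \emph{split} if the hyperplanes with $\kappa_s>0$ are pairwise orthogonal. Then $c<1$. Otherwise $c_i<c$ for all $p$ and $i$. Indeed, if $c_i=c$, then the normal subgroup generated by the $s$ with $\kappa_s>0$ preserves $V_i$. It therefore has several irreducible factors, which $W$ permutes transitively. A reflection can move a subspace to an orthogonal one only if that subspace is a line, so the situation is split. In both cases $\beta_i>0$ on $\bar I$.

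\subsection{The metrics}

The next two statements are essentially due to Couwenberg, Heckman and Looijenga \cite{CHL}; see also \cite{dBP}. We give proofs, since we need uniformity up to $\beta=0$.

\begin{lemma}\label{chart}
Near $p\neq0$ there are $W_p$-equivariant holomorphic coordinates $z=x-p+O(|x-p|^2)$, analytic in $t\in\bar I$, in which $\nabla$ is the product of the trivial connection on $V_0$ and the connections of the $W_i$. In these coordinates $E=p+\beta(z_0+\sum z_i/\beta_i)$.
\end{lemma}
\begin{proof}
Let $\Omega'$ be the part of $\Omega$ coming from $W_p$. Put $\nabla'=d-t\Omega'$, $C=\sum_{s\in W_p}\kappa_s\Pi_s$, and let $\rho$ be the field $x-p$. The eigenvalues of $tC$ lie in $[0,1)$, so $j-tC$ and $j-t\operatorname{ad}C$ are invertible for $j\ge1$. In particular, a holomorphic $\nabla'$-parallel field vanishing at $p$ is zero.

The Frobenius method gives a unique holomorphic matrix $J$ with $J(p)=1$ such that the form $\Theta=dJ-t(\Omega'J-J\Omega)$ vanishes on $\rho$. By flatness, $\Theta$ is covariantly closed. Cartan's formula then shows that its lowest homogeneous term, of degree $j\geq1$, is killed by $j-t\operatorname{ad}C$. So $\Theta=0$, and $J$ intertwines $\nabla$ and $\nabla'$.

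Put $e^1=(JE-p)/\beta$ and $e^0=(1-tC)^{-1}\rho$. When $\beta=0$, the field $JE-p$ is parallel, hence zero. So $e^1$ is analytic in $t$. We have $\nabla'e^1=J$, $\nabla'e^0=\mathrm{Id}$, and $e^1-e^0$ vanishes to second order at $p$.

Let $e^\tau=e^0+\tau(e^1-e^0)$. It is equivariant, hence tangent to the hyperplanes, so $\nabla'e^\tau$ is holomorphic and invertible near $p$. Along the flow of $-(\nabla'e^\tau)^{-1}(e^1-e^0)$, the components of $e^\tau$ in a $\nabla'$-parallel frame are constant. For $\tau=0$ and $\tau=1$ these components are affine coordinates for $\nabla'$ and $\nabla$ respectively. So the time-one flow gives the required chart. Finally, both sides of the formula for $E$ have the same covariant derivative and the same value at $p$.
\end{proof}

\begin{prop}\label{forms}
There are $W$-invariant parallel Hermitian forms $h=h_t$, analytic in $t\in\bar I$, with $h_0$ the standard form. They are positive definite on $I$. If $\beta=0$, then $h$ is semidefinite with kernel $\C E$. In the chart at $p$ we have $h=q\oplus\bigoplus\lambda_ih_i$, where $q$ is a constant form on $V_0$, and $\phi=h(E,E)/\beta^2$ is given by
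\begin{equation}\label{local}
\phi=l(p)/\beta+2\Re l(z_0)+q(z_0,z_0)+\sum\lambda_i\phi_i(z_i),\qquad l=q(\cdot,p)/\beta .
\end{equation}
Here $q$, $l$ and $\lambda_i$ are analytic on $\bar I$, with $\lambda_i>0$ and $l(p)>0$.
\end{prop}

In affine coordinates where $E/\beta$ is the position vector, $\phi$ is a Hermitian form. Thus $h(\xi,\xi)=\phi_{\xi\bar\xi}$, the function $\phi$ is homogeneous of degree $2\beta$, and
\begin{equation}\label{hess}
\phi_{\xi\xi}+t\,\partial\phi(\Omega_\xi\xi)=0\qquad(\xi\in V).
\end{equation}

\begin{proof}
We use induction on $n$. In the split case we take $h=\sum|x_j|^{-2ct}|dx_j|^2$, in suitable orthonormal coordinates.

In general, compare the monodromy representation of $B$ on $V$ with its conjugate dual, over $\C[[t]]$. They agree modulo $t$, and $\sigma$ acts in both as a pseudo-reflection with the same eigenvalue. If they agree modulo $t^j$, their difference at order $j$ is a cocycle which vanishes on the $\sigma^{o(s)}$. It factors through $W$, so it is a coboundary. Hence the two representations are isomorphic. The linear system defining invariant Hermitian forms therefore has a one-dimensional kernel for generic $t$. Removing common zeros, we get an analytic solution which vanishes nowhere on $\bar I$.

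For small $t$, the $V_i$ are distinct nontrivial simple modules over the braid group of $W_p$. This gives the decomposition of $h$ in the chart, which persists by analyticity. Formula \eqref{local} follows, and it shows that $\phi$ is continuous on $V\smallsetminus0$. It remains to prove positivity in the non-split case. Choose $n-1$ independent roots with a connected graph of non-orthogonality, and $p^*\neq0$ orthogonal to them. At $p^*$ we have $h=q\oplus\lambda_1h_1$, with $\dim V_0=1$.

Suppose that $0<t\in I$ and $h\ge0$. Then $\log\phi$ is plurisubharmonic on $V\smallsetminus0$. If $\phi(p)=0$, then $\phi(p+w\xi)=O(|w|^{2\beta'})$, where $\beta'=\min(1,\beta_i)>\beta$. For generic $\xi$, the function $\log\phi(p+w\xi)-2\beta'\log|w|$ is then subharmonic on $\C$ and tends to $-\infty$, which is impossible. So $\phi>0$, and $q>0$ at $p^*$. If $\lambda_1=0$ there, then $h$ has rank one and $\log\phi$ is pluriharmonic on $V\smallsetminus0$. This is impossible too, since it tends to $+\infty$ on affine lines. Hence $h$ is definite, and by continuity it is so on all of $I$.

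Suppose now that $\beta=0$. In the charts, the form $h(\cdot,E)$ equals $q(dz_0,p)$. So it is holomorphic on $V\smallsetminus0$. It is also invariant under dilations, so it vanishes by Hartogs' theorem. Therefore $l$ is analytic. As $h\ne0$, we have $\lambda_1>0$ at $p^*$. Thus $\ker h=\C E$, and all $\lambda_i$ are positive at every $p$.

By \eqref{local}, the limit of $\beta\phi$ at $\beta=0$ is the constant $l(p)$. If it were $0$, then $\phi$ would converge to a continuous plurisubharmonic function on $\PP(V)$. That function would be constant, contradicting $h\ne0$.
\end{proof}

For $t\in I$, the flat metric $g_t=\Re h_t$ makes $X$ a Riemannian cone over $S_t=\{x\in X:\phi(x)=1\}$.

\subsection{The main inequality}

\begin{prop}\label{ineq}
For $t\in I$ and every tangent vector $\xi$ of $X$, we have
\[ |\partial\phi(\Omega_\xi\xi)|\le\frac c\beta\,h(\xi,\xi). \]
\end{prop}
\begin{proof}
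We may assume $t>0$. By \eqref{hess}, the claim at a point $x$ reads $|\phi_{\xi\xi}|\le(ct/\beta)\phi_{\xi\bar\xi}$. In the split case this is clear, since $\phi=\beta^{-2}\sum|x_j|^{2\beta}$.

Otherwise we may assume, by density, that $\xi\in X$ and that $x,\xi$ span a plane which meets the hyperplanes in distinct lines. Put $f(\zeta)=\phi(x+\zeta\xi)$ and $u=f_{\zeta\bar\zeta}$. We shall show that $u$ is the Riesz potential of a nonnegative function.

\emph{Step 1: $(-\Delta)^\beta u(\zeta)\ge0$ whenever $x'=x+\zeta\xi$ lies in $X$.}
Write $h(w)$ for the matrix of $h$ at $\xi+wx'$, and $\partial$ for $\partial/\partial w$. Then
\[ \partial h=-h\omega,\qquad\omega=\sum_s\frac{t\kappa_s\Pi_s}{w-w_s},\qquad h(w)=|w|^{-2ct}h_{x'+\xi/w}. \]
Up to a positive constant, $(-\Delta)^\beta u(\zeta)$ is the principal value of the area integral of $(u(\zeta)-u(\zeta+\zeta'))|\zeta'|^{-2-2\beta}$. Setting $\zeta'=1/w$, we are reduced to showing that the Hermitian matrix
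\[ M=\lim_{r\to\infty}\int_{|w|<r}\big(h(w)-|w|^{-2ct}h_{x'}\big) \]
is negative semidefinite.

The equation $\theta'-\omega\theta=1$ has a holomorphic solution vanishing at each pole $w_s$. Near infinity it has a meromorphic solution $w/\beta+O(1)$. Both statements hold because $0<t\kappa_s<1$ at the poles and $0<ct<1$. For any solution,
\[ \bar\partial(\theta^*h)=h,\qquad\partial(\theta^*h)+\theta^*h\omega=0. \]
Use cutoff functions to combine these local matrices $\theta^*h$ into one matrix $\Sigma_0$. Then $h-\bar\partial\Sigma_0$ is smooth with compact support. Its integral is $M$ by Stokes' formula: the poles contribute nothing, and the circle $|w|=r$ contributes $\pi r^{2\beta}h_{x'}/\beta+O(r^{-2ct})$.

Let $\Sigma_1$ be the convolution of $h-\bar\partial\Sigma_0$ with $1/\pi w$. It is holomorphic near the poles and near infinity, where $\Sigma_1=M/\pi w+O(w^{-2})$. Put $\Sigma=\Sigma_0+\Sigma_1$ and $\Lambda=\partial\Sigma+\Sigma\omega$. Since $\bar\partial\Sigma=h$, the matrix $\Lambda$ is holomorphic off the poles. Near the poles and near infinity it equals $\Sigma_1'+\Sigma_1\omega$. In particular $\Lambda=-\beta M/\pi w^2+O(w^{-3})$. Now
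\[ 0\le\Lambda h^{-1}\Lambda^*=\partial(\Sigma h^{-1}\Lambda^*), \]
and we integrate this identity over $\C$.

By Proposition \ref{forms}, $h^{-1}$ is bounded near $w_s$, and $h^{-1}\Pi_s$ tends to $0$ there. So $\Sigma h^{-1}\Lambda^*=o(|w-w_s|^{-1})$, and the poles give no boundary term. At infinity, $\Sigma h^{-1}\Lambda^*=-M/\pi\bar w+o(|w|^{-1})$. Hence $\int\Lambda h^{-1}\Lambda^*=-M$, and $M\le0$.

\emph{Step 2: $u=|\zeta|^{-2ct}*\mu$ for a function $\mu\ge0$.}
For test functions, convolution with $|\zeta|^{-2ct}$ inverts $(-\Delta)^\beta$ up to a positive constant. Decompose $u$ dyadically around each singular point and around infinity. A piece of scale $r$ is a rescaled test function, taken from a bounded family. Its amplitude $a$ is $r^{-2t\kappa_s}$ near a singular point and $r^{-2ct}$ near infinity.

For such a piece $v$, the function $|\zeta|^{-2ct}*|(-\Delta)^\beta v|$ is $O(a(1+\delta/r)^{-2ct})$ at distance $\delta$ from the centre. These bounds are summable at regular points, since $\kappa_s<c$. We may therefore add up the inversion formulas and apply Step 1.

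\emph{Step 3.}
Let $m=(|\zeta|^{-2ct}\bar\zeta/\zeta)*\mu$, so that $|m|\le u$. We have
\[ \partial^2|\zeta|^{2\beta}=-ct\beta\,|\zeta|^{-2ct}\bar\zeta/\zeta,\qquad\partial\bar\partial|\zeta|^{2\beta}=\beta^2|\zeta|^{-2ct}. \]
By \eqref{local}, the second distributional derivatives of $f$ are locally integrable. It follows that $\bar\partial(f_{\zeta\zeta}+ct\,m/\beta)=\partial u-\partial u=0$. So $f_{\zeta\zeta}+ct\,m/\beta$ is entire. It tends to $0$ at infinity, hence it vanishes, and $|f_{\zeta\zeta}|\le ct\,u/\beta$.
\end{proof}

\subsection{Monotonicity}

From now on, holomorphic vector fields act on functions as real vector fields. A dot denotes $\partial/\partial t$.

\begin{lemma}\label{log}
Let $t$ range over a compact subset of $I$. There is a constant $C$ such that $|A\phi|\le C\sup|A|\cdot\phi$ on $X\cap\{|x|\le1\}$, for every $W$-equivariant holomorphic field $A$ on $\{|x|<2\}$.
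\end{lemma}
\begin{proof}
As $A(0)=0$, homogeneity and the Schwarz lemma reduce the claim to $|x|=1$. There it follows from \eqref{local}, by induction on the rank and compactness.
\end{proof}

\begin{theor}\label{mono}
There are $W$-equivariant diffeomorphisms $\Phi_t:S_0\to S_t$, smooth in $t\in I$ and with $\Phi_0=\mathrm{Id}$, such that $\Phi_t^*g_t$ is nonincreasing and $\beta^{-2}\Phi_t^*g_t$ is nondecreasing. If $c\ge1$, then $\Phi_t^*g_t\to0$ locally uniformly as $t\to1/c$.
\end{theor}
\begin{proof}
Consider Moser's vector field for the K\"ahler forms, corrected by a dilation:
\[ Z=-\tfrac14\grad\dot\phi-\frac{c}{2\beta^2}E. \]
We have $\grad\phi=2E/\beta$ and $E\dot\phi=2\beta\dot\phi-2c\phi$. Hence $\dot\phi+Z\phi=0$. Differentiating \eqref{hess} shows that the $(2,0)$-part of the covariant Hessian of $\dot\phi$ is $-\partial\phi(\Omega_\xi\xi)$. Its $(1,1)$-part is $\dot h$. Therefore
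\[ (\dot g+\mathcal L_Zg)(\xi,\xi)=\Re\partial\phi(\Omega_\xi\xi)-\frac c\beta\, g(\xi,\xi). \]
By Proposition \ref{ineq}, this lies between $-(2c/\beta)g(\xi,\xi)$ and $0$. So the flow $\Phi_t$ of $Z$ has the two monotonicity properties, provided it exists for all $t\in I$.

Fix $x_0\in X$ and put $\psi=\beta^{-1}\log(\phi/\phi(x_0))$. By Proposition \ref{forms}, $\psi$ is analytic in $t\in\bar I$, and $\partial\bar\partial\psi$ defines a K\"ahler metric $g'_t$ on $\PP(X)$ for all $t\in\bar I$. On vectors killed by $\partial\phi$, we have $g=\beta\phi\,g'$ and $d\dot\phi=\beta\phi\,d\dot\psi$. So $Z$ projects to the $g'$-gradient of $-\dot\psi/4$, which is smooth on $\bar I\times\PP(X)$. We claim that the flow of this projection exists on all of $\bar I$. Since $\phi$ is conserved, this will also show that $\Phi_t$ exists on $I$.

Suppose that a trajectory accumulates at a point $[p]$ with $p\notin X$. In the chart at $p$, put $z_0'=z_0-l(z_0)p/l(p)$ and
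\[ A_1=\sum z_i/\beta_i,\quad m_1=\sum\lambda_i\phi_i,\qquad A_2=A_1+z_0',\quad m_2=m_1+q(z_0',z_0'). \]
Then $\grad m_j=2A_j$ and $A_j\phi=2m_j$. The quotients $\mu_j=m_j/\beta\phi$ are functions on a neighbourhood of $[p]$ in $\PP(V)$, and these two identities give
\[ \dot\mu_j+Z\mu_j=\dot A_j\phi/2\beta\phi. \]
Here $\beta\phi$ is bounded above and below near $p$. The fields $\dot A_j$, differentiated at fixed $x$, are holomorphic and $W_p$-equivariant. By \eqref{local} and Lemma \ref{log}, $\dot A_2\phi$ is bounded.

The field $\dot A_1$ vanishes on $V_0$. Its $V_0$-component is $W_p$-invariant, so it is $O(\sum|z_i|^2)=O(m_1)$. Hence $\dot A_1\phi=O(m_1)$. Thus $\mu_2$ and $\log\mu_1$ are Lipschitz in $t$ along the trajectory, as long as it stays in the chart. As $\mu_2$ vanishes only at $[p]$, the trajectory converges to $[p]$. But $\log\mu_1$ stays bounded, a contradiction.

Finally, put $\eta=\operatorname{Im}\partial\phi$. We have $\eta(Z)=0$, because $\dot\phi$ is invariant under the unit circle. Cartan's formula gives $\dot\eta+\mathcal L_Z\eta=-c\eta/\beta$, so $\Phi_t^*\eta_t=\beta\eta_0$. On $S_t$ we have $g=\beta g'+\eta^2$. Since the flow on $\PP(X)$ extends to $\beta=0$, the last assertion follows.
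\end{proof}

\section{The case of complex braid groups}

Theorem \ref{main} is compatible with products, so we keep the notation of section 4. Let $\hat Y_t$ be the metric completion of the universal cover of $S_t$, and $Y_t=N\backslash\hat Y_t$. Let $\hat C_t$ and $C_t$ be the Euclidean cones over them. Theorem \ref{mono} identifies all the $\hat Y_t$ equivariantly. The resulting distances, on $\hat Y$ as well as on $Y$, satisfy
\begin{equation}\label{lip}
d_{t'}\le d_t\le\frac{\beta(t)}{\beta(t')}\,d_{t'}\qquad(t\le t').
\end{equation}
If $c\ge1$, the diameter of any compact set tends to $0$ as $t\to1/c$, since the regular part is dense.

\begin{prop}\label{induction}
For $t\in I$, the space $\hat Y_t$ is a spherical model and the cone $\hat C_t$ is good. If $c<1$, then $Y_1$ is the round sphere of dimension $2n-1$ and $G$ is finite. Theorem \ref{main} holds for $B$.
\end{prop}

We prove this by induction on $n$. By Berestovskii's theorem \cite[II.3.14]{BH}, a cone is CAT(0) exactly when its base is CAT(1). So the cones $C_{i,t}$ of the groups $W_i$ are CAT(0) for all $t\in\bar I$.

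\subsection{Short loops}

Call a loop $\R/\Z\to Y$ \emph{shrinkable} if, for some $L<2\pi$, it can be contracted through $L$-Lipschitz loops. The next lemma is due to Bowditch \cite{Bow} in the locally compact case; see also \cite[Ch.~9]{AKP}. We recall the argument, as our spaces need not be locally compact.

\begin{lemma}\label{loops}
Let $Y$ be a complete, locally CAT(1) length space, and let $L<2\pi$. Among $L$-Lipschitz loops, the shrinkable ones form an open and closed set. Each of them can be contracted through $L$-Lipschitz loops with its base point fixed. The space $Y$ is CAT(1) if and only if all loops with Lipschitz constant less than $2\pi$ are shrinkable.
\end{lemma}
\begin{proof}
We use the patchwork theorem \cite[Ch.~9]{AKP}. It states that any local geodesic of $Y$ lifts along an open, locally isometric map from an open subset of a complete CAT(1) space. So the endpoint map, on local geodesics of length less than $\pi$, is a local homeomorphism to $Y\times Y$. Its local inverses are uniformly Lipschitz for lengths at most $L/2$, and the length varies by at most the displacement of the ends.

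Let $\gamma$ be a path of length less than $\pi$. By completeness, $\tau\mapsto(\gamma(0),\gamma(\tau))$ lifts to a family of local geodesics starting from the constant one. Each of them is no longer than $\gamma|_{[0,\tau]}$. The last one, the \emph{straightening} of $\gamma$, depends continuously on $\gamma$. It equals $\gamma$ if $\gamma$ is a local geodesic.

The condition that the two halves of an $L$-Lipschitz loop have the same straightening is therefore open and closed. So it holds for shrinkable loops. Conversely, if it holds, we straighten both halves progressively and then retract them. This contracts the loop through $L$-Lipschitz loops.

If the condition always holds, then points at distance less than $\pi$ are joined by a unique geodesic, which depends continuously on them. Then $Y$ is CAT(1) by \cite[II.4.9]{BH}. The converse is clear.
\end{proof}

\subsection{Curvature}

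For $n=1$, we have $\hat Y_t=\R$, and $Y_t$ is a circle of length $2\pi\beta k_s/o(s)$. This length is at least $2\pi$, with equality at $t=1$. Assume now $n\geq2$.

By \eqref{local}, a point of $\hat Y_t$ above $p$ has a neighbourhood isometric to a ball in the unit sphere of $V_0\times\prod\hat C_{i,t}$, centred in $V_0$. Its stabilizer $B_p$ is the braid group of $W_p$. The quotient $B\backslash\hat Y_t$ is the compact space $\{\phi=1\}/W$. Loops can be pushed into the regular part, so $\hat Y_t$ is simply connected. The tangent cones are good by induction.

\emph{The maps $G(B_p)\to G$ are injective.}
Suppose first that $c<1$, and take $t=1$. By induction, the $C_{i,1}$ are Euclidean spaces and the $G(B_p)$ are finite. So $\{\phi=1\}/W$ is a compact spherical orbifold with local groups $G(B_p)$. Such an orbifold is a quotient of the round sphere \cite[III.G.1.13]{BH}. The regular part of this sphere has its fundamental group normally generated by meridians, which are the $\sigma^{k_s}$. Hence the deck group is $G$, the local groups inject, and the sphere is $Y_1$.

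Suppose next that $c\ge1$, and take $t=1/c$. Near $[p]$, the metric $g'$ is the product of a Euclidean metric on $V_0/\C p$ and multiples of the $g_i$. Let $D_p$ be a small ball about the apex of the CAT(0) cone $(V_0/\C p)\times\prod C_{i,t}$. It maps to $\PP(V)/W$. By the injectivity in lower rank, its points above a nearby point $[p']$ have neighbourhoods isomorphic to balls in $D_{p'}$.

The germs of isometries between the $D_p$ over $\PP(V)/W$ form a groupoid. Locally, it is given by the action of the deck group of $D_p$, in which only the identity fixes an open set. So it is Hausdorff, and it is complete because $\PP(V)/W$ is compact. A connected, Hausdorff, complete groupoid of local isometries of nonpositive curvature is developable \cite[III.G.2.15]{BH}. Thus there is a space with an action of a group $\Gamma$, with quotient $\PP(V)/W$ and with the $D_p$ as local models. Its regular part is an orbifold covering of $\PP(X)/W$, which gives a morphism $B\to\Gamma$. The restriction to each $B_p$ has the same kernel as $B_p\to G(B_p)$. So the morphism factors through $G$, and $G(B_p)$ injects.

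In both cases, $Y_t$ is now locally isometric to the unit spheres of the CAT(0) cones $V_0\times\prod C_{i,t}$. Hence it is locally CAT(1) for every $t\in I$.

\emph{The space $Y_{t_0}$ is CAT(1) for every $t_0\in I$.}
Let $\gamma$ be a loop which is $L$-Lipschitz for $d_{t_0}$, with $L<2\pi$. By \eqref{lip}, it is $L$-Lipschitz at all later times. Suppose that it is shrinkable at a time $t'$. By Lemma \ref{loops} and \eqref{lip}, it is then shrinkable at every $t\in[t_0,t']$ with $\beta(t)/\beta(t')<2\pi/L$. Finitely many such steps lead back to $t_0$. So it suffices to find one time $t'\geq t_0$ at which $\gamma$ is shrinkable.

If $c<1$, take $t'=1$. Suppose that $c\ge1$. By Lemma \ref{loops}, after increasing $L$ slightly, we may assume that $\gamma$ is piecewise smooth and lies in the regular part. The fundamental group of that part is $N$. So $\gamma$ is piecewise smoothly homotopic there to a product of lassos, whose heads are small circles around the singular set. These circles are shrinkable at time $t_0$, hence at all later times. As $t\to1/c$, the Lipschitz constants of the homotopy and of the lassos tend to $0$, by Theorem \ref{mono}. We contract the heads by Lemma \ref{loops} and then retract the tails. Thus $\gamma$ is shrinkable for $t$ near $1/c$.

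If $c\geq1$, every compact subset of $Y$ lies in a small convex ball of some $Y_t$. So $Y$ is weakly contractible. If $c<1$, it is a sphere of odd dimension. Hence $\hat Y_t$ is a model.

\subsection{Rules}

We first treat the round sphere. This is the only place where the polynomial relations are used for rewriting.

\begin{lemma}\label{round}
Suppose that $c<1$ and $t=1$. If no point of $G\bar y$ is antipodal to $\bar x$, then $F_{<\pi}(x,y)=H$.
\end{lemma}
\begin{proof}
If $n=1$, then $\sigma$ translates $\R$ by $2\pi/k_s$. So $F_{<\pi}$ contains $k_s$ consecutive powers of $\sigma$. They span $H$, since $a_{s,0}$ is invertible.

Let $n\ge2$. The sets $\M_L$ of Proposition \ref{rewrite} are empty for $L\le\pi$ close to $\pi$. Hence $F_{\le\pi-\eps}(x,y)=F_{\le\pi+\eps}(x,y)$ for some $\eps>0$. So $F_{<\pi}(x,y)$ is locally constant in $y$ on the complement of the excluded orbit. This complement is connected, as $\dim S_1\geq3$. Given $b\in B$, moving $y$ close to $b^{-1}x$ shows that $b\in F_{<\pi}(x,y)$.
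\end{proof}

We now show that $\hat C_{t_0}$ is good. Condition (C1) follows from Proposition \ref{rewrite}(1). Condition (C2) is trivial unless $|u|=|v|>0$. In that case let $x,y\in\hat Y$ be the directions of $u,v$. We need a $(P,B_y)$-reduced set $\M$, with $d_{t_0}(\bar x,\bar\nu\bar y)\ge\pi$ for all $\nu\in\M$, such that $P\M B_y$ spans $H$ modulo $F_{<\pi}(x,y)$.

Choose a small $\eps>0$ such that no $d_{t_0}(\bar x,g\bar y)$ lies in $(\pi-3\eps,\pi)$. Scalar multiplication by $e^{i\theta}$ lifts to a flow on $\hat Y$ which commutes with $B$. Using it, choose $y'$ within $\eps$ of $y$, with the same stabilizer, such that Lemma \ref{round} applies to $(x,y')$ if $c<1$.

Choose a continuous, strictly increasing function $f$ on $\bar I\cap[t_0,1]$, with $f(t_0)=\pi-2\eps$ and $f<\pi$. For $t>t_0$ in $I$, let $\M^t$ be the set $\M_{f(t)}$ attached by Proposition \ref{rewrite} to $x,y',P$ in $\hat Y_t$. Let $\M$ be the union of the $\M^t$. If $c<1$, we add the sets $\M_L$ of $\hat Y_1$ for $f(1)<L<\pi$.

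The function $d_t(\bar x,g\bar y')-f(t)$ is strictly decreasing in $t$, and it depends only on the double coset of $g$. So the different pieces of $\M$ lie over different double cosets, and $\M$ is reduced. Each $\nu\in\M$ satisfies $d_{t_0}(\bar x,\bar\nu\bar y')>\pi-2\eps$, by \eqref{lip}. By the choice of $\eps$, it follows that $d_{t_0}(\bar x,\bar\nu\bar y)\ge\pi$.

For $b\in B$, let $\tau(b)$ be the first time $t\ge t_0$ in $I$ with $d_t(x,by')\le f(t)$, if there is one. These times form a well-ordered set. Indeed, suppose that $\tau(b_j)$ decreases strictly to $t$. By \eqref{lip}, $d_t(x,b_jy')$ would tend to $f(t)$ from above, which contradicts Proposition \ref{rewrite}(1).

If $\tau(b)=t_0$, then $b\in F_{<\pi}(x,y)$. If $\tau(b)=t>t_0$, then $b$ is a linear combination of elements of $P\M^tB_y$ and of braids with smaller $\tau$. By induction, $b$ lies in the required span whenever $\tau(b)$ is defined. If $c\geq1$, it is always defined, since distances tend to $0$. If $c<1$, the remaining braids are covered by Lemma \ref{round} and by induction on $L\in(f(1),\pi)$. This proves (C2).

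Condition (C3) is trivial if $P=B$ or $v=0$. Otherwise $P=B_x$ for some $x\in\hat Y$, and we add to the set $\M$ above the sets $\M_L$, $L<\pi$, attached to $x,y,P$ in $\hat Y_{t_0}$. So $\hat C_{t_0}$ is good. Taking for $v$ a regular point in (C3) and applying \S\ref{basis}, we obtain Theorem \ref{main} for $B$. This completes the proof of Proposition \ref{induction}.

\section{The case of Artin groups}

Let $B$ be the Artin group of $(W,S)$. Suppose that $T\subset S$ generates a finite subgroup. Let $\hat C_T$ be the product of the cones $\hat C_0$ of its irreducible factors, and $C_T$ the product of the cones $C_0$. Let $\hat D_T\subset\hat C_T$ and $D_T\subset C_T$ be the preimages of the real points of the reflection representation.

For $0<r\le1$, the maps $x+iy\mapsto x+iry$ preserve the hyperplane complement and are $1$-Lipschitz. Lifting them and letting $r\to0$, we get equivariant $1$-Lipschitz retractions onto $\hat D_T$ and $D_T$. So these subcones are length spaces for the induced metrics. Moreover $\hat D_T$ is good, and $D_T$ is convex in $C_T$, hence CAT(0).

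The faces of a lifted closed chamber have the standard parabolic subgroups as stabilizers. Thus $\hat D_T$ and $D_T$ are the polyhedral cones obtained by gluing Euclidean chambers, indexed by $B_T$ and $G(B_T)$ respectively, according to the cosets of these subgroups.

Let $K$ be the fundamental chamber of the Davis complex of $W$, with the piecewise Euclidean metric of Moussong. The Davis complex is CAT(0) \cite[Ch.~12]{Dav}. Let $p\in K$ have stabilizer generated by $T$. The tangent cone of the Davis complex at $p$ splits as $\R^T\times C'$, where the stabilizer acts on the first factor only (see \cite[\S4.4]{CD}). In particular $C'$ is CAT(0).

Glue copies of $K$ indexed by $B$, identifying $(b,p)$ with $(b',p)$ when $b^{-1}b'\in B_T$. This gives the modified Deligne complex $\hat Y$ of \cite{CD}, which is simply connected. Its quotient $Y=N\backslash\hat Y$ is the coset complex with its Moussong metric. The tangent cone of $\hat Y$ at $p$ is $\hat D_T\times C'$, which is good.

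By section 5, the maps $G(B_T)\to G(B_{T'})$ for $T\subset T'$ are injective. So the $G(B_T)$ form a simple complex of groups over $K$, with direct limit $G$. Its local developments have the tangent cones $D_T\times C'$, which are CAT(0). By \cite[II.12.28]{BH}, the local groups of a nonpositively curved simple complex of groups over a finite simply connected complex inject into the direct limit, and the development is CAT(0). Hence $Y$ is CAT(0), and $\hat Y$ is a Euclidean model.

Given a parabolic subgroup $P$, choose $x$ with $B_x=P$ and $y$ with $B_y=1$. By Proposition \ref{rewrite}, the set $\M=\bigcup_{L\geq0}\M_L$ is $(P,1)$-reduced. By induction on $d(x,by)$, the set $P\M$ spans $H$. Theorem \ref{main} now follows from \S\ref{basis}.

It remains to prove the assertion of Theorem \ref{cat} on finite subgroups. For an Artin group, a finite subgroup of $G$ fixes a point of the CAT(0) space $Y$. So we are reduced to complex braid groups, and then to irreducible ones. If $c<1$, then $G$ itself is finite. If $c\ge1$, an orbit of the subgroup has small diameter in $Y_t$ for $t$ near $1/c$. The subgroup fixes the circumcentre of this orbit \cite[II.2.7]{BH}, so it lies in some $G(B_p)$ of smaller rank. We conclude by induction.

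\end{document}
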